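# Classification of all free boundary minimal annuli and Möbius bands in the unit ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fraser and Sargent classified the $S^1$-invariant free boundary minimal annuli and Möbius bands in $\mathbb B^N$. We remove the symmetry hypothesis. Every nonplanar free boundary minimal annulus or Möbius band lies in $\mathbb B^4$ and is given by an explicit formula in terms of a Hill potential with at most two gaps. We characterize the potentials that occur. We deduce that the critical catenoid and the critical Möbius band are the only embedded examples in every dimension, while immersed examples occur in continuous families.

## 1. Introduction

A *free boundary minimal surface* in $\mathbb B^N$ is a nonconstant weakly conformal harmonic map $u$, smooth up to the boundary, with $|u|=1$ and $\partial_\nu u\parallel u$ on the boundary. Branch points are allowed. If the image lies in a plane, $u$ is a branched cover of an equatorial disc, and we call it *planar*.

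### Previous results

- Fraser and Sargent [FSa], building on [FTY], classified the annuli and Möbius bands whose induced metric is $S^1$-invariant.
- Fraser and Schoen [FS2] characterized the critical catenoid and the critical Möbius band among immersions by first Steklov eigenfunctions. In [FS3] they proved local uniqueness of both, and noted that uniqueness of embedded annuli in $\mathbb B^N$ was unknown.
- Fernández, Hauswirth and Mira [FHM], and Kapouleas and McGrath [KM], constructed countably many nonrotational immersed annuli in $\mathbb B^3$. The classification of all annuli in $\mathbb B^3$ is posed as an open problem in [FHM].
- Toro [To] showed that there are no Möbius bands in $\mathbb B^3$.
- In 2026, Chodosh and Gianocca [CG] and Parise and Zhu [PZ] proved that the critical catenoid is the only embedded annulus in $\mathbb B^3$. Souam [So] weakened the hypothesis to embedded boundary curves.

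Our classification assumes no symmetry, embeddedness or spectral condition, and holds in every dimension.

### The surfaces

For $a,b\ge0$ and $0\le s,s'<\pi/2$, let $D$ be the domain obtained from
$$\{\operatorname{Re}q>0,\ \operatorname{Im}q>0\}\cup\{0<\operatorname{Im}q<\pi\}$$
by removing the four slits
$$(-\infty,a]+\tfrac{i\pi}2,\qquad [0,b]+i\pi,\qquad i[0,s],\qquad i[\pi-s',\pi].$$
Let $q(E)$ map the upper half-plane $\mathbb H$ conformally onto $D$. We normalize it to send $-1$ to the end $-\infty+\frac{3\pi i}4$, $1$ to the end $-\infty+\frac{\pi i}4$, and $\infty$ to the end in the first quadrant. Define $T>0$ by $q=2T\sqrt E+O(E^{-1/2})$.

The point $i\pi/2$ has preimages $\tau_-\le\tau_+$ in $(-1,1)$, which coincide exactly when $a=0$. Call $D$ **balanced** if $\tau_+=-\tau_-=:\tau$. For each $(a,b,s)$, exactly one $s'$ makes $D$ balanced (Lemma 5).

For balanced $D$, let $\mathsf E\subset\mathbb R$ be the closure of the preimage of the horizontal sides. It is a half-line with at most two gaps removed. There is a *left gap* in $(-\infty,-1)$ if $b>0$, and a *right gap* in $(1,\infty)$ if $s>0$. Let $\operatorname{Iso}(\mathsf E)$ be the torus of real finite-gap potentials $U$ for which
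$$-\psi''+U\psi=E\psi \tag{1}$$
has spectrum $\mathsf E$. Let $p$ be $\pi$ times the integrated density of states. Write $p_-$ and $p_+$ for its values on the left and right gaps, with the value $0$ for an absent gap. Put
$$m=p(\tau)+p(-\tau),\qquad n=p(\tau)-p(-\tau).$$

For $-1<E<1$, let $\psi_E$ be the limit from $E+i0$ of the solution of (1) that decays at $+\infty$ and equals $1$ at $0$. Write $f^*(z)=\overline{f(\bar z)}$ and $W(f,g)=fg'-f'g$. On the strip $\Sigma=\{z=x+iy:|y|\le T\}$ define
$$u(z)=C\Big(F_1(z)+F_1(\bar z),\ \int_{\bar z}^{z}\psi_\tau\psi_{-\tau}^*\Big)\in\mathbb C^2,
\qquad F_1=\lim_{E\to\tau}\frac{W(\psi_E,\psi_{-E})}{2E}. \tag{2}$$
Note that $F_1'=\psi_\tau\psi_{-\tau}$.

### New results

**Theorem 1.** (a) *Let $D$ be balanced, and let $\ell>0$ satisfy*
$$p_-\ell,\ p_+\ell,\ n\ell\in\pi\mathbb Z,\qquad m\ell\in2\pi\mathbb Z. \tag{3}$$
*For every $U\in\operatorname{Iso}(\mathsf E)$ and a suitable $C>0$, formula (2) defines a free boundary minimal immersion into $\mathbb B^4$. Its domain is the annulus $\Sigma/(z\sim z+\ell)$ if $n\ell/\pi$ is even, and the Möbius band $\Sigma/(z\sim\bar z+\ell)$ if $n\ell/\pi$ is odd. If $a=0$, it lies in $\mathbb B^3$.*

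(b) *Up to conformal reparametrization and linear isometry, every nonplanar free boundary minimal annulus or Möbius band in $\mathbb B^N$ is one of these.*

In particular, every such surface spans at most four dimensions and is invariant under the reflection $(u_1,u_2)\mapsto(u_1,-u_2)$.

If there are no gaps, $U$ is constant. Then (2) is congruent to a multiple of $\big(\frac{\cosh my}{m}e^{imx},\frac{\sinh ny}{n}e^{inx}\big)$, with second component $y$ when $n=0$. This is the Fraser–Sargent list. An $S^1$-invariant metric forces $U$ to be constant, by (5) below, so Theorem 1 contains their classification.

**Theorem 2.** *For every $N$, an embedded free boundary minimal annulus in $\mathbb B^N$ is congruent to the critical catenoid. An embedded free boundary minimal Möbius band is congruent to the critical Möbius band.*

This is new for $N\ge4$. The other Möbius bands of [FSa] are called embedded there, but their central circles are multiply covered.

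**Theorem 3.** *There are infinitely many continuous one-parameter families of pairwise noncongruent, nonrotational, immersed free boundary minimal annuli in $\mathbb B^3$. The same holds for Möbius bands in $\mathbb B^4$.*

We do not determine the full set of integers that occur in (3).

**Method.** We use a Lax system of the kind Pohlmeyer [Po] found for harmonic maps. We compose two boundary reflections, following Sklyanin [Sk]; Kilian and Smith [KS] applied that idea to annuli of nonzero constant mean curvature. The use of commuting holonomies goes back to Hitchin [Hi], and the use of slit domains to Marchenko and Ostrovskii [MO]. The main new step is a count of zeros. A positivity argument locates almost all zeros of certain entire functions, and the few that remain bound both the dimension and the number of gaps.

## 2. Tools

### Finite-gap theory

Let $\mathsf E=[E_0,E_1]\cup\dots\cup[E_{2g},\infty)$ and $\Delta=\prod(E-E_j)$. Let $\mathcal C$ be the compact Riemann surface of $\sqrt\Delta$, with sheet interchange $\sigma$ and conjugation $P\mapsto\bar P$. With $k=\sqrt E$, the function $1/k$ is a coordinate at $\infty$. We identify $\mathbb C\setminus\mathsf E$ with the sheet on which $\operatorname{Im}k>0$ near $\infty$. The following facts are standard ([GH, Ch. 1], [BBEIM, Ch. 3]).

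**(F1)** $\operatorname{Iso}(\mathsf E)$ is a $g$-torus on which translation acts as a linear flow. It contains every smooth real periodic potential with spectrum $\mathsf E$. Its elements are $\ell$-periodic if and only if $p\ell\in\pi\mathbb Z$ on each gap. On $\mathsf E$ we have $dp=\prod_{j=1}^g(E-\gamma_j)\,dE/(2\sqrt\Delta)$, where this form has integral zero over each gap.

**(F2)** Each $U\in\operatorname{Iso}(\mathsf E)$ is meromorphic on $\mathbb C$. Its Baker–Akhiezer function $\psi(z,P)$ solves (1) and is meromorphic in $z$, with poles at the same points as $U$. In $P$ it is meromorphic on $\mathcal C\setminus\{\infty\}$. Its poles there are bounded by a fixed divisor $\mathcal D$, which has one point over each closed gap. At $\infty$, the function $e^{-ikz}\psi=1+O(1/k)$ is holomorphic.

**(F3)** Over the interior of a band, $\psi(\cdot,P)$ and $\psi(\cdot,\sigma P)=\psi(\cdot,P)^*$ are independent, and $\psi_E=\psi(\cdot,E+i0)$. If $U$ is $\ell$-periodic, so is $\log\psi_E(x)-ip(E)x$.

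### Two lemmas

**Lemma 4.** *Let $f$ be entire, and suppose that for $|k|\ge2$*
$$|f(k^2)|\le C|k|^A\exp\Big(2T\sum_{i=1}^M|\operatorname{Re}\omega_ik|\Big),\qquad|\omega_i|=1.$$
*Suppose that for each $j\in\{j_0,j_0+1,\dots\}$ we are given $M$ zeros $\zeta\neq0$ of $f$ with $2T|\zeta|^{1/2}=\pi j+o(1)$. No zero may be listed more often than its multiplicity. Then $f$ equals $\prod(1-\cdot/\zeta)$ times a polynomial of degree at most $\frac12\big(A+M(2j_0-1)\big)$.*

*Proof.* Assume $f\not\equiv0$, and apply Jensen's formula to $f(k^2)$ on $|k|=R$. The mean of $\log|f|$ is at most $4MTR/\pi+A\log R+O(1)$. By Stirling's formula, the listed zeros contribute
$$4MTR/\pi-\big(M(2j_0-1)+o(1)\big)\log R.$$
Each further zero contributes $2\log R+O(1)$, which bounds their number. Since $f$ has order less than $1$, Hadamard's theorem finishes the proof. ∎

**Lemma 5.** *For each $(a,b,s)$ there is exactly one $s'$ for which $D$ is balanced. It satisfies $s'>s$ and depends continuously on $(a,b,s)$.*

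*Proof.* The points $\tau_\pm$ and the preimages of the vertices depend continuously on the four parameters, by kernel convergence for uniformly locally connected boundaries [Pom, Cor. 2.4].

Let $D_1\subsetneq D$ arise by increasing $s'$ or $b$, and let $q_1$ be its map. Then $f=q^{-1}\circ q_1$ is a nonaffine self-map of $\mathbb H$ that fixes $\pm1$. It is real and analytic on an open half-line containing $[-1,\infty)$. Its Nevanlinna measure is therefore nonzero and supported in $(-\infty,-1)$. So $f$ is strictly concave on $[-1,1]$, and $f(E)>E$ on $(-1,1)$. Hence $\tau_\pm$ decrease strictly in $s'$ and in $b$.

This comparison also applies to $b=\infty$, where we keep only the part of $D$ in $0<\operatorname{Im}q<\pi$. For $s'=s$ that domain is symmetric, so $\tau_++\tau_-=0$. Hence $\tau_++\tau_->0$ for $s'=s$ and finite $b$.

As $s'\to\pi/2$, circular arcs about $i\pi/2$ show that the extremal distance from $[-1,\tau_-]$ to $[1,\infty]$ tends to infinity. So $\tau_-\to-1$, while $\tau_+$ decreases. The sum therefore vanishes exactly once. ∎

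## 3. Reduction to four dimensions

In Sections 3–5, $u$ is a nonplanar free boundary minimal annulus in $\mathbb B^N$. For a Möbius band we pass to the orientation cover. Lift $u$ to an $\ell$-periodic map on a strip $\Sigma=\{|y|\le T\}$. Put $\Gamma_\pm=\{y=\pm T\}$ and $\Gamma=\Gamma_-\cup\Gamma_+$. The dot product is complex bilinear.

The map $\phi=u_x-iu_y$ is holomorphic, and $\phi\cdot\phi=0$. By Hopf's lemma, $u_y=-ru$ on $\Gamma$, with $r>0$ on $\Gamma_-$ and $r<0$ on $\Gamma_+$. Write $u_x=r\mathbf t$ and $\mathbf t'=-ru+\mathbf n/r$, so that $|\mathbf t|=1$ and $\mathbf n\perp u,\mathbf t$. Then on $\Gamma$
$$\phi=r(\mathbf t+iu),\qquad \phi'=\beta\phi+\mathbf n,\qquad \beta:=r'/r+ir. \tag{4}$$
As in [FS1], the holomorphic function $\phi'\cdot\phi'$ equals $|\mathbf n|^2$ on $\Gamma$, so it is a nonnegative constant. If it vanished, $\phi$ would have constant direction and $u$ would be planar. We rescale $z$ so that $\phi'\cdot\phi'=1$.

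**Proposition 6.** *After a further rescaling of $z$, there are $\tau\in[0,1)$, a periodic holomorphic function $U$, and a holomorphic map $\Phi$ with $\operatorname{Re}\Phi=u$, such that*
$$U=\tfrac12\beta'+\tfrac14\beta^2-r^{-2}\quad\text{on }\Gamma, \tag{5}$$
$$\Phi''''-4U\Phi''-2U'\Phi'=-4\tau^2\Phi. \tag{6}$$
*If $\tau>0$, then $u$ lies in $\mathbb R^4$ and $\Phi_1,\dots,\Phi_4$ is a basis of the scalar solutions of (6). If $\tau=0$, then $u$ lies in $\mathbb R^3$ and $\Phi_1,\Phi_2,\Phi_3,\Phi_4:=i$ is such a basis.*

The proof has five steps.

### Step 1: a linear system with a boundary reflection

For $X=(F,G)\in\mathbb C\oplus\mathbb C^N$, put $A(w)X=(w\cdot G,-Fw)$. The system
$$X'=\lambda A(\phi)X \tag{7}$$
preserves $X\cdot X$. On $\Gamma$, substitute
$$F=\lambda\,u\cdot v+if,\qquad G=v-i\lambda fu.$$
This substitution is invertible for $\lambda\ne\pm i$. It turns (7) into
$$f'=\lambda r\,u\cdot v,\qquad v'=\lambda rfu-\lambda^2(u\cdot v)u_x, \tag{8}$$
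and it gives
$$X\cdot X=v\cdot v+\lambda^2(u\cdot v)^2-(1+\lambda^2)f^2. \tag{9}$$

Let $R$ be the reflection in the hyperplane orthogonal to $(1,-\lambda u)$. It replaces $i$ by $-i$ in the substitution. So along $\Gamma$ it carries solutions of (7) to solutions of the same system with $\bar\phi$ in place of $\phi$.

For real $\lambda$, let $V_\pm$ be the real space of solutions for which $(f,v)$ is real on $\Gamma_\pm$. It is Lorentzian by (9). It is the fixed space of the conjugation $C_\pm$ given on $\Gamma_\pm$ by $X\mapsto\overline{RX}$.

Let $\mathsf T$ be the propagator of (7) from $x-iT$ to $x+iT$. Put $\overline{\mathsf T}(\lambda)=\overline{\mathsf T(\bar\lambda)}$ and $R_\pm=R(x\pm iT)$. At the point $x-iT$, the matrix of $C_-C_+$ is
$$K(x,\lambda)=R_-\overline{\mathsf T}^{-1}R_+\mathsf T\in SO(N+1,\mathbb C).$$
This is meromorphic in $\lambda$, with poles only at $\pm i$. Since $R_\pm-I$ have rank one, the minors of $K$ have at most double poles.

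With $R_0=\operatorname{diag}(-1,I)$ we have $K(-\lambda)=R_0K(\lambda)R_0$. Near $\lambda=0$,
$$R=R_0(I-2\lambda A(u))+O(\lambda^2),\qquad \mathsf T=I+\lambda A\Big(\int\phi\,dz\Big)+O(\lambda^2).$$
Since $R_0A=-AR_0$ and $\operatorname{Re}(\phi\,dz)=du$, the linear terms in $K$ cancel. Thus $K=I+O(\lambda^2)$.

### Step 2: growth of the minors

The space $\mathcal E=\operatorname{span}(\phi,\phi',\phi'')$ is nondegenerate, because $\phi\cdot\phi=\phi\cdot\phi'=0$ and $\phi'\cdot\phi'=-\phi\cdot\phi''=1$. Put $U=-\frac14\phi''\cdot\phi''$. Then
$$\phi'''-4U\phi'-2U'\phi\in\mathcal E^\perp .$$
Choose a smooth periodic frame $\nu_i$ of $\mathcal E^\perp$. Its derivatives are orthogonal to $\phi$ and $\phi'$, so they lie in $\mathcal E^\perp+\mathbb C\phi$.

For $\lambda=k^2$ with $|k|\ge2$, use the coordinates
$$Y=(F,\ kG\cdot\phi,\ G\cdot\phi',\ k^{-1}G\cdot\phi'';\ G\cdot\nu_i).$$
Then (7) becomes
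$$dY=(kJ\,dz+O(1))Y,\qquad J(Y_0,Y_1,Y_2,Y_3;*)=(Y_1,Y_2,Y_3,Y_0;0). \tag{10}$$
The first four rows of the error term are $O(1/k)$. The matrix $J$ is normal, with nonzero eigenvalues $\pm1,\pm i$. By Gronwall's inequality, every exterior power of $\mathsf T$ is $O(e^{2T(|\operatorname{Re}k|+|\operatorname{Im}k|)})$ in these coordinates. The same holds for $\overline{\mathsf T}^{-1}$ in the coordinates built from $\bar\phi$.

Let $G^\perp$ be the part of $G$ orthogonal to $u$ and $\mathbf t$. On $\Gamma$, uniformly in $k$,
$$|Y|\asymp|F|+|k|\,|G\cdot(\mathbf t+iu)|+|k|^{-1}|G\cdot u|+|G^\perp|.$$
The reflection $R$ fixes $G\cdot\mathbf t$ and $G^\perp$, and it sends
$$F\mapsto F-2\frac{F-\lambda G\cdot u}{1+\lambda^2},\qquad G\cdot u\mapsto-G\cdot u+2\frac{G\cdot u+\lambda F}{1+\lambda^2}.$$
So $R$ is uniformly bounded from the $\phi$-coordinates to the $\bar\phi$-coordinates, and back.

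The exterior powers of the change of coordinates $X\mapsto Y$, and of its inverse, are $O(|k|)$. Hence every minor of $K$, and so every minor of $K-I$, is
$$O\big(|k|^2e^{4T(|\operatorname{Re}k|+|\operatorname{Im}k|)}\big). \tag{11}$$

### Step 3: a rotation angle

For real $\lambda\ge0$, the monodromy (translation by $\ell$) is a Lorentz transformation of both $V_\pm$. So it has at most one eigenvalue of modulus greater than $1$. Such an eigenvalue is real and simple, and its eigenvector is null.

For large $k>0$, consider the cone of vectors $Y$ within angle $C/k$ of the line $\mathbb C(1,1,1,1;0)$, with $C$ a large constant. By (10), this cone is forward invariant along every horizontal line, and solutions in it grow. By Brouwer's theorem it contains an eigenvector of the monodromy.

Let $(\lambda_0,\infty)$, with $\lambda_0\ge0$, be the maximal interval on which the expanding eigenvalue exists. Let $X=(F,G)$ be its eigenvector.

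By (9), for a nonzero null element of $V_\pm$, the function $f=\operatorname{Im}F$ never vanishes on $\Gamma_\pm$. Normalize $X\in V_-$ with $\operatorname{Im}F>0$ on $\Gamma_-$. Choose $\alpha$ such that $e^{-i\alpha}X\in V_+$ and $\operatorname{Im}(e^{-i\alpha}F)>0$ on $\Gamma_+$. The eigenvalue is positive, say $e^{\kappa\ell}$.

By the argument principle, $F$ has no zeros in $\Sigma$. So we can fix $\arg F$, and a real analytic function $\alpha(\lambda)$, by requiring
$$0<\arg F<\pi\ \text{ on }\Gamma_-,\qquad \alpha<\arg F<\alpha+\pi\ \text{ on }\Gamma_+.$$
Since $\log F-\kappa z$ is holomorphic and periodic,
$$\alpha<\operatorname{mean}_{\Gamma_+}\arg F=2T\kappa+\operatorname{mean}_{\Gamma_-}\arg F.$$
As $\lambda\downarrow\lambda_0$ we have $\kappa\to0$. After scaling, $X$ subconverges to a nonzero null element of $V_-$, for which the last mean is less than $\pi$. Hence **$\alpha<\pi$ somewhere**.

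Now let $k\to\infty$. On $\Gamma_-$ we have $F'=(k+O(1))F$ and, by (8), $\operatorname{Im}F'=r\operatorname{Re}F$. So $\operatorname{Im}F=O(|F|/k)$ and $\operatorname{Re}F\ne0$. As $\operatorname{Im}F$ grows, $r\operatorname{Re}F>0$. Thus $\arg F=o(1)$ on $\Gamma_-$. On $\Gamma_+$, where $r<0$, the same argument gives $\arg F=\alpha+\pi+o(1)$.

The sum $\mathcal Y=Y_0+\dots+Y_3$ satisfies $\mathcal Y=4F(1+O(1/k))$ and $\mathcal Y'/\mathcal Y=k+O(1/k)$. So $\arg F$ increases by $2Tk+o(1)$ across the strip, and
$$\alpha=2Tk-\pi+o(1).$$
Consequently there are $\lambda_2<\lambda_3<\cdots$ with $\alpha(\lambda_j)=(j-1)\pi$ and $2T\sqrt{\lambda_j}=\pi j+o(1)$.

### Step 4: counting zeros

Let $\rho$ be the rank of $K-I$ for generic $\lambda$. It is even, because $K\in SO(N+1,\mathbb C)$.

The matrix $K$ commutes with the monodromy. For $\lambda>\lambda_0$ it therefore preserves the nondegenerate plane spanned by the expanding and contracting eigenvectors, and also the orthogonal complement of that plane. On the plane its eigenvalues are $e^{\pm2i\alpha}$. So the rank of $K-I$ is at most $\rho-2$ at $\pm\lambda_j$, and every $\rho\times\rho$ minor has a double zero there.

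Multiply such a minor by $(1+\lambda^2)^2$. By (11), Lemma 4 applies with $A=10$, $M=4$ and $j_0=2$. It gives
$$(1+\lambda^2)^2\Lambda^\rho(K-I)=\prod_j(1-\lambda^2/\lambda_j^2)^2\,B(\lambda),\qquad \deg B\le11 .$$
Since $K-I=O(\lambda^2)$, the nonzero polynomial matrix $B$ is divisible by $\lambda^{2\rho}$. Hence $\rho\le4$.

Suppose $\rho=2$. Then the even function $\operatorname{tr}K$ equals $N-1+2\cos2\alpha$ for $\lambda>\lambda_0$. After removing its principal parts at $\pm i$, it is entire of order at most $1/2$ and bounded on $\mathbb R$. By Phragmén–Lindelöf it is then constant, which contradicts $\alpha\to\infty$. So $\rho=4$.

Because $K$ is orthogonal, $K-I$ and its transpose have the same image $\mathcal I$. Let $\Omega(x,\lambda)$ be the Plücker vector of $\mathcal I$, written with coprime polynomial entries in $\lambda$. The matrix $\lambda^{-8}B$ has degree at most $3$ and is a polynomial multiple of $\Omega\Omega^{\mathsf t}$. Hence **$\Omega$ has degree at most one in $\lambda$**.

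### Step 5: conclusion

Transport $\Omega(0,\lambda)$ along $\Gamma_-$ by (7). The result is $\Omega(x,\lambda)$ times a zero-free entire function of $\lambda$. By (10) this function has order at most $1/2$, so it is constant. We may thus assume $\Omega'=\lambda A(\phi)\Omega$.

The space $\mathcal I$ is $C_-$-invariant for generic real $\lambda$, so we may take $\Omega(x,0)$ real. Moreover $R_0\Omega(-\lambda)=\pm\Omega(\lambda)$. Writing $e_0=(1,0)$, we obtain two cases, with $\gamma\in\Lambda^3\mathbb C^N$ and $\omega\in\Lambda^4\mathbb C^N$. In both we use that, for generic large $\lambda$, the expanding solution lies in $\mathcal I$ and satisfies $F\neq0$ and $\phi\cdot G\ne0$.

*Case 1: $\Omega=e_0\wedge\gamma+\lambda\omega$.* Then
$$\gamma'=0,\qquad\omega'=-\phi\wedge\gamma,\qquad\iota_\phi\omega=0.$$
At a point where $\omega\ne0$, the projection of $\mathcal I$ to $\mathbb C^N$ would be orthogonal to $\phi$, which is false. So $\omega=0$, and $\phi$ lies in the complexification of a fixed real 3-space. Since $u=-u_y/r$ on $\Gamma$, the map $u$ lies in that space. Put $h=0$, and let $\Phi$ be a primitive of $\phi$ with real part $u$.

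*Case 2: $\Omega=\omega+\lambda e_0\wedge\gamma$.* Then
$$\omega'=0,\qquad\gamma'=\iota_\phi\omega,\qquad\phi\wedge\gamma=0.$$
Let $\mathbb R^4$ be the space defined by $\omega$. Then $\mathcal I$ is a graph $\{F=\lambda\Phi\cdot G\}$ over $\mathbb C^4$, where $\gamma=\iota_\Phi\omega$ and $0\neq\Phi\in\mathbb C^4$. The equations say that $\phi\in\mathbb C^4$, $\Phi'=\phi$ and $\Phi\cdot\phi=0$. These identities extend holomorphically to $\Sigma$.

Differentiating shows that $\Phi$ spans the nondegenerate line $\mathcal E^\perp\subset\mathbb C^4$, that $\Phi\cdot\Phi$ is constant, and that $\Phi\cdot\phi'''=1$.

On $\Gamma$, complete $u,\mathbf t,\mathbf n$ to an orthonormal frame with a vector $\mathbf b$. Then
$$\mathbf n'=(-\mathbf t+h\mathbf b)/r,\qquad \mathbf b'=-h\mathbf n/r$$
for a real function $h$. Hence $\Phi=c\,(\mathbf b+h(\mathbf t+iu))$ with $c^2=\Phi\cdot\Phi$. The equation $\Phi'=\phi$ reads $c(h'/r+ih)=1$. So $h=\operatorname{Im}(1/c)$ is constant on each line, and $c=1/(ih)$. It follows that $\operatorname{Re}\Phi=u$ and $\Phi\cdot\Phi=-h^{-2}$.

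In both cases $\Phi''''-4U\Phi''-2U'\Phi'=-h^2\Phi$. Differentiating (4) gives
$$U=\tfrac12\beta'+\tfrac14\beta^2-\frac{1+h^2}{4r^2}\quad\text{on }\Gamma.$$
Rescaling $z$ gives (5) and (6), with $\tau=|h|/\sqrt{1+h^2}$. The statements about bases follow from the independence of $\phi,\phi',\phi''$, together with $\Phi$ in Case 2. ∎

## 4. The potential is real and has at most two gaps

Let $\mathcal H_E$ be the space of solutions of (1) on $\Sigma$, and put $d=1-E^2$. By (5), equation (1) is equivalent along $\Gamma$ to the system
$$\psi'=\Big(\frac\beta2+\frac{iE}r\Big)\psi+\frac{\tilde\psi}r,\qquad
\tilde\psi'=\Big(\frac{\bar\beta}2-\frac{iE}r\Big)\tilde\psi-\frac{d}r\,\psi . \tag{12}$$
The first equation defines $\tilde\psi$. This function solves (1) with potential $\bar U$.

For real $E$, (12) shows that the Hermitian forms
$$H_\pm(\psi)=\frac{|\tilde\psi|^2+d|\psi|^2}{|r|}=\pm W\big(\psi,\overline{\tilde\psi}\big)\qquad\text{on }\Gamma_\pm \tag{13}$$
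do not depend on $x$. They are invariant under the monodromy. In the coordinates $(\psi,\psi')$ at any point, each has determinant $d$.

Let $\mathcal F_E$ be the space of scalar solutions of (6) with $\tau$ replaced by $E$. For $\psi\in\mathcal H_E$ and $\varphi\in\mathcal H_{-E}$ we have $W(\psi,\varphi)'=2E\psi\varphi$. Three more differentiations show that
$$W:\mathcal H_E\otimes\mathcal H_{-E}\to\mathcal F_E$$
is an isomorphism for $E\ne0$. By (12), on $\Gamma$,
$$(r+i\partial)W(\psi,\varphi)=\psi\tilde\varphi-\tilde\psi\varphi,\qquad
(r-i\partial)W(\tilde\psi,\tilde\varphi)=d\cdot(\psi\tilde\varphi-\tilde\psi\varphi). \tag{14}$$
Taking $E=1$ and $\tilde\psi=\tilde\varphi=0$ shows that the kernel of $r+i\partial$ lies in $\mathcal F_1$. So, on either boundary line, **$r+i\partial$ is injective on $\mathcal F_E$ when $E^2\ne1$**.

**Lemma 7.** *Near $E=\pm\tau$ we have $H_+-H_-=O(E^2-\tau^2)$.*

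*Proof.* For $0<|E|<1$, define antilinear maps $j_\pm$ of $\mathcal H_E$ by $j_\pm\psi=d^{-1/2}\overline{\tilde\psi}$ on $\Gamma_\pm$. By (12) and (13), $j_\pm^2=-1$ and $j_-j_+=H_-^{-1}H_+$. The last operator is positive with determinant $1$. Call its eigenvalues $e^{\pm\epsilon(E)}$, with $\epsilon\ge0$.

Let $J_\pm=j_\pm\otimes j_\pm$ act on $\mathcal F_E$. By (14), on $\Gamma_\pm$,
$$(r+i\partial)J_\pm F=\overline{(r+i\partial)F}.$$
The boundary condition $u_y=-ru$ says that $(r+i\partial)(i\Phi_j)$ is real on both lines. Let $F_j\in\mathcal F_E$ have the same initial data at $0$ as $i\Phi_j$. Then $F_j=i\Phi_j+O(E^2-\tau^2)$ on compact sets, together with derivatives. The injectivity of $r+i\partial$ gives $J_\pm F_j=F_j+O(E^2-\tau^2)$.

So the eigenvalue $e^{\epsilon(E)+\epsilon(-E)}$ of $J_-J_+$ is $1+O(E^2-\tau^2)$. Hence $\epsilon=O(E^2-\tau^2)$. ∎

For $E=-\eta^2$ with $\eta$ large, the cone argument of Step 3 gives Floquet solutions satisfying, on $\Sigma$,
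$$\psi_1'/\psi_1=\eta+O(1/\eta),\qquad\psi_2'/\psi_2=-\eta+O(1/\eta).$$
Let $(-\infty,E_0)$ be the maximal interval on which the monodromy of (1) has an eigenvalue off the unit circle. We have $E_0\le-1$, because $H_\pm>0$ on $(-1,1)$.

**Lemma 8.** *For each $j=\frac32,2,\frac52,3,\dots$ there is a point $E<E_0$ with $2T\sqrt{|E|}=\pi j+o(1)$ at which $H_+=H_-$ if $j\notin\mathbb Z$, and $H_+=-H_-$ if $j\in\mathbb Z$. These points are distinct.*

*Proof.* For $E<E_0$, the monodromy lies in $SU(1,1)$, so its trace is real. Its eigenvalues are then $e^{\pm\kappa\ell}$, positive by continuity from $E=-\infty$. The eigenvectors $\psi_1,\psi_2$ are null for both forms.

A nonzero solution that vanishes somewhere on $\Gamma_\pm$ has $H_\pm>0$. So $\psi_1$ and $\psi_2$ have no zeros on $\Gamma$. By continuity from $E=-\infty$, they have none in $\Sigma$.

For the same reason, $\zeta=\psi_1/\psi_2$ maps $\Gamma_\pm$ into
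$$\Pi_\pm=\{w:H_\pm(\psi_1-w\psi_2)>0\}.$$
This is a half-plane with $0$ on its boundary. Normalize so that $\Pi_-=\mathbb H$ and $0<\arg\zeta<\pi$ on $\Gamma_-$. Define a continuous function $\vartheta(E)$ by $\Pi_+=e^{i\vartheta}\mathbb H$ and $\vartheta<\arg\zeta<\vartheta+\pi$ on $\Gamma_+$. Comparing the means of $\arg\zeta$ on the two lines gives $\vartheta<\pi+4T\kappa$. So $\vartheta<2\pi$ near $E_0$.

Now let $\eta\to\infty$, and rescale so that $\psi_1=\psi_2=1$ at a given boundary point. Since $\psi_2$ is null,
$$H_\pm(\psi_1,\psi_2)=(\tilde\psi_1-\tilde\psi_2)\overline{\tilde\psi_2}/|r|=-2i\operatorname{sgn}(r)\,\eta^3(1+o(1)).$$
Hence the half-plane $\Pi_\pm/\zeta$ tends to $\operatorname{sgn}(r)\mathbb H$. In the earlier normalization, this says that $\arg\zeta=o(1)$ on $\Gamma_-$ and $\arg\zeta=\vartheta+\pi+o(1)$ on $\Gamma_+$. Therefore
$$\vartheta=4T\eta-\pi+o(1).$$

So $\vartheta$ takes each value $(2j-1)\pi\ge2\pi$. In the basis $\psi_1,\psi_2$, both forms are off-diagonal and have the same determinant. They are thus equal when $\Pi_+=\Pi_-$ and opposite when $\Pi_+=-\Pi_-$. ∎

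**Proposition 9.** *The potential $U$ is real on $\mathbb R$, and $r(\bar z)=-r(z)$. The spectrum $\mathsf E$ of (1) has at most two gaps. On $\mathbb R$,*
$$H_+-H_-=4S(E)\operatorname{Im}(\bar\psi\psi'),\qquad S=c\,(E^2-\tau^2)\prod_j(1-E/\zeta_j), \tag{15}$$
*where $c\ne0$ and the $\zeta_j$ are the points of Lemma 8 with $j\notin\mathbb Z$.*

*Proof.* On $\Gamma_\pm$ the terms in $E^2$ cancel in (13). So, with $E=k^2$, the forms $H_\pm$ are $O(|k|^3)$ in the coordinates $(\psi,\psi'/k)$. In these coordinates, transport from a real point $x$ to $x\pm iT$ is $O(e^{T|\operatorname{Re}k|})$.

Write $H_\pm$ in terms of $\psi(x)$ and $\psi'(x)$. The coefficients of $|\psi|^2$, $\bar\psi\psi'$ and $|\psi'|^2$ extend to entire functions of $E$. They are $O(|k|^Ae^{2T|\operatorname{Re}k|})$ with $A=3,2,1$ respectively.

Apply Lemma 4 to $H_+-H_-$, with $M=1$ and $j_0=\frac32$. The polynomial factors have degrees at most $2,2,1$. By Lemma 7 each is divisible by $E^2-\tau^2$. Hence
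$$H_+-H_-=S(E)\big(c_1(x)|\psi|^2+\operatorname{Re}(c_2(x)\bar\psi\psi')\big),$$
with $c_1$ real. This is independent of $x$ for every solution $\psi$. Differentiating gives $\operatorname{Re}c_2=0$ and $2c_1+c_2'=0$. So $c_1=0$ and $c_2$ is constant, and the remaining term gives $c_2\operatorname{Im}U=0$. Since $H_+\not\equiv H_-$, we have $c_2\neq0$. So $U$ is real and (15) holds.

Since $\det H_+=\det H_-$, the matrix of $H_0=\frac12(H_++H_-)$ is real. Hence $H_+(\psi)=H_-(\psi^*)$. Testing this on a solution that vanishes at a boundary point gives $r(\bar z)=-r(z)$.

Apply Lemma 4 to $H_0$, with $j_0=2$. The degrees are at most $3,2,2$. So $\det H_0$ is a square times a nonzero polynomial of degree at most $5$. As $H_0$ is invariant under the real monodromy, $\det H_0$ is nonnegative on the bands and nonpositive off them. So there are at most five band edges. ∎

## 5. The slit domain

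We have $E_0=\min\mathsf E$ and $[-1,1]\subset\mathsf E$.

On $\Gamma_-$ we have $\overline{U(z)}=U(z+2iT)$. So there is an endomorphism $\mathcal A$ of $\mathcal H_E$ with $(\mathcal A\psi)(z+2iT)=i\tilde\psi(z)$ for $z\in\Gamma_-$. It is entire in $E$ and commutes with the monodromy. Its eigenvalue on $\psi(\cdot,P)$ is a holomorphic function $\chi$ on $\mathcal C\setminus\{\infty\}$:
$$r\psi'(z,P)-\big(\tfrac12r\beta+iE\big)\psi(z,P)=-i\chi(P)\,\psi(z+2iT,P),\qquad z\in\Gamma_-. \tag{16}$$
By (F2), $\chi=k^2e^{2Tk}(1+O(1/k))$. Write $\chi^\sigma=\chi\circ\sigma$. By (12), $\chi\chi^\sigma=\det\mathcal A=E^2-1$.

Over a band, (13) and (16) give $H_-(\psi)=-2\bar\chi\operatorname{Im}(\bar\psi\psi')$, so $\chi$ is real there. Likewise $H_+(\psi)=H_-(\psi^*)=2\chi^\sigma\operatorname{Im}(\bar\psi\psi')$. Comparing with (15), we get
$$\chi=S+Q\sqrt\Delta,\qquad S^2-Q^2\Delta=E^2-1,$$
with $Q$ real and entire. Since $S(\pm1)\ne0$, the interval $[-1,1]$ lies in the interior of a band.

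On $\mathbb H$, define $q=\log\big(\chi/\sqrt{E^2-1}\big)=2Tk+O(1/k)$. Then $S=\sqrt{E^2-1}\,\cosh q$.

**Proposition 10.** *The function $q$ is the conformal map of a balanced domain $D$, with the present $T$, $\tau$ and $\mathsf E$.*

*Proof.* **Boundary values.** We have $\operatorname{Re}q=0$ on $\mathbb R\setminus\mathsf E$, and $\operatorname{Im}q$ is locally constant on $\mathsf E\setminus\{\pm1\}$. At band edges $q\in i\pi\mathbb Z$. Since $S$ has no zeros in the finite gaps, $q$ takes the same value at both ends of each gap.

Near $\pm1$ we have $q=\frac12\epsilon_\pm\log(E\mp1)+O(1)$, with $\epsilon_\pm\in\{1,-1\}$. Thus $q(E_0)=\frac{i\pi}2(\epsilon_++\epsilon_-)$.

If $\operatorname{Im}q(E_0)\le0$, then $\cosh q$ has at least $j$ zeros in $(-(\pi j/2T)^2,E_0)$ for large integers $j$. By (15) it has only $j-1$. Hence $\epsilon_\pm=1$. On $\mathsf E$, therefore, $\operatorname{Im}q$ equals $\pi$ to the left of $-1$, equals $\pi/2$ between $\pm1$, and equals $0$ to the right of $1$.

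**Critical points.** The differential $dq=\frac12d\log(\chi/\chi^\sigma)$ has the form
$$dq=\frac{Z(E)\,dE}{(E^2-1)\sqrt\Delta},$$
where $Z$ is a real polynomial of degree $g+2$. By Rolle's theorem, $Z$ has a zero in each of the $g$ gaps.

We have $q'>0$ just to the right of $\pm1$ and near $+\infty$, and $q'<0$ just to the left of $\pm1$. So $Z$ has an odd number of zeros in $(-1,1)$. In $(1,\infty)$, the number of zeros has the same parity as the number of gaps.

This leaves exactly one further zero, and it must lie in $(-\infty,-1)$. By Rolle's theorem, any bounded band not containing $[-1,1]$ contains this zero in its interior. So there is at most one gap on each side of $[-1,1]$.

**The image.** As $E$ increases along $\mathbb R$, the curve $q(E)$ starts down the imaginary axis. It turns left by a right angle at each band edge, and it reverses at each zero of $Z$. It therefore traces the boundary of the region described in Section 1, with slits of lengths $b,s,s'\ge0$. Since $\pm\tau$ are the zeros of $S$ in $(-1,1)$, we have $a\ge0$ and $\tau_\pm=\pm\tau$.

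Each slit is traversed once in each direction. So the argument principle shows that $q$ is univalent onto the slit region. That region is then connected, which forces $s,s'<\pi/2$. ∎

## 6. Proof of Theorem 1

Now start with any balanced $D$ and any $U\in\operatorname{Iso}(\mathsf E)$. The functions
$$S=\sqrt{E^2-1}\,\cosh q,\qquad Q=\sqrt{E^2-1}\,\sinh q/\sqrt\Delta$$
are real and locally bounded along $\mathbb R$, so they are entire. Put $\chi=S+Q\sqrt\Delta$. As before, $\chi\chi^\sigma=E^2-1$ and $\chi=k^2e^{2Tk}(1+O(1/k))$.

**Lemma 11.** *Let $z\in\Sigma$. Let $f$ be meromorphic on $\mathcal C\setminus\{\infty\}$, with poles bounded by $\mathcal D$, and suppose $f=e^{ikz}O(1/k)$. Then $f=0$.*

*Proof.* Extend $q$ to $\mathbb C\setminus\mathsf E$ by $q(\bar E)=-\overline{q(E)}$, and put
$$w=\exp\big(\tfrac yT(q-\tfrac{i\pi}2)\big).$$
On both sides of $\mathsf E$ we have $\operatorname{Re}w\ge0$, and $w>0$ over $(-1,1)$. Also $w=O(|E\mp1|^{-1/2})$ at $\pm1$, and $w=O(|e^{2yk}|)$ at infinity.

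Let $\mu_j$ be the projections of the points of $\mathcal D$. The form $\omega=\prod(E-\mu_j)\,dE/\sqrt\Delta$ has constant sign along the oriented boundary of $\mathbb C\setminus\mathsf E$.

The form $f(P)\overline{f(\bar P)}\,w\,\omega$ is holomorphic on this sheet, and it is $O(k^{-2})\,dk$ at infinity. By Cauchy's theorem, the boundary integral of $|f|^2w\,\omega$ vanishes. Taking real parts gives $f=0$. ∎

**No poles.** If $\psi$ had a pole at some $z\in\Sigma$, its leading Laurent coefficient would contradict Lemma 11. So $\psi$ and $U$ are holomorphic on $\Sigma$.

**The function $r$.** Matching expansions at infinity and applying Lemma 11, we find smooth functions $r,w$ on $\Gamma_-$ such that
$$\tilde\psi:=-i\chi\,\psi(z+2iT)=r\psi'-(w+iE)\psi .$$
For $P$ over a band, conjugate this identity at $\sigma P$ and multiply by $-i\chi(P)$. This gives
$$\bar r\tilde\psi'-(\bar w-iE)\tilde\psi=(E^2-1)\psi.$$
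Substitute for $\tilde\psi$, and compare the coefficients of $E\psi'$, $\psi'$, $E\psi$ and $\psi$. We obtain
$$r=\bar r,\qquad r(r'-2\operatorname{Re}w)=0,\qquad 2\operatorname{Im}w=r^2,\qquad r^2U-rw'+|w|^2=-1.$$
So $r$ is real and nowhere zero, and $w=r\beta/2$. Equations (5), (12), (14) and (16) now hold on $\Gamma_-$.

**The boundary condition.** On $(-1,1)$ write $q=i\pi/2+\delta(E)$. Then $\chi=-\sqrt d\,e^{\delta}$ and $\chi^\sigma=\sqrt d\,e^{-\delta}$. Balancing gives $\delta=O(E^2-\tau^2)$ near $\pm\tau$. Put
$$F_1=\frac{W(\psi_E,\psi_{-E})}{2E},\qquad F_2=\frac{W(\psi_E,\psi^*_{-E})}{2E}.$$
By (14) and (16), for $z\in\Gamma_-$,
$$(rF_1+iF_1')(z)=-e^{\delta(E)+\delta(-E)}\big(rF_1(\bar z)-iF_1'(\bar z)\big),$$
$$(rF_2+iF_2')(z)=e^{\delta(E)-\delta(-E)}\big(rF_2(\bar z)-iF_2'(\bar z)\big).$$
Let $E\to\tau$. When $\tau=0$, use that $F_2=O(1/E)$ and $\delta=O(E^2)$. We obtain $u_y=-ru$ on $\Gamma_-$ for the map (2). The condition on $\Gamma_+$ follows from the symmetry $u(\bar z)=(u_1(z),-u_2(z))$.

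**Proof of (a).** The map $u$ is harmonic. It is conformal because $F_1'F_1^{*\prime}=F_2'F_2^{*\prime}$. It is an immersion because $|\nabla u|^2$ is a constant multiple of
$$(|\psi_\tau|^2+|\psi_\tau^*|^2)(|\psi_{-\tau}|^2+|\psi_{-\tau}^*|^2)>0.$$
On $\Gamma$ we have $u\cdot u_x=-u_y\cdot u_x/r=0$. So $|u|$ is a nonzero constant there, the same on both lines by symmetry. Choose $C$ to make it $1$.

By (F1) and (3), $U$ is $\ell$-periodic. Hence
$$u(z+\ell)=(e^{im\ell}u_1,\ e^{in\ell}u_2). \tag{17}$$
So $u$ descends to the stated quotient. By the maximum principle it maps into the ball. If $a=0$, then $\tau=0$ and $u_2$ is purely imaginary.

**Proof of (b).** Given a surface $u$, Sections 3–5 produce a balanced $D$ and a potential $U\in\operatorname{Iso}(\mathsf E)$. Let $\hat u$ be the map (2) built from them. Both maps have the same function $r$, since (16) determines it.

The coordinates of $\hat u$ are real parts of functions $F\in\mathcal F_\tau$ with $\operatorname{Re}(r+i\partial)F=0$ on $\Gamma_-$. By the injectivity of $r+i\partial$, such functions are real combinations of the $\Phi_j$. So $\hat u=Lu$ for a real linear map $L$.

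Along $\Gamma_-$, the bilinear form $Lv\cdot Lv'-v\cdot v'$ vanishes on $(u,u)$, $(u,\mathbf t)$ and $(\mathbf t,\mathbf t)$. Differentiate using the Frenet equations of Section 3. The form then vanishes successively on
$$(u,\mathbf n),\ (\mathbf t,\mathbf n),\ (u,\mathbf b),\ (\mathbf t,\mathbf b),\ (\mathbf n,\mathbf n),\ (\mathbf n,\mathbf b),\ (\mathbf b,\mathbf b),$$
where the pairs with $\mathbf b$ are omitted if $h=0$. So $L$ is an isometry.

Finally, the surface is the quotient of $\Sigma$ by $z\mapsto z+\ell$ or by $z\mapsto\bar z+\ell$, for some $\ell$. In either case $r$ is $\ell$-periodic, since $r(\bar z)=-r(z)$. By (5), so is $U$. Now (F1) and (17) give (3), with the stated parity of $n\ell/\pi$. ∎

## 7. Embedded surfaces

**Lemma 12.** *If $D$ is balanced with $b=0$ and $s>0$, then $m>p_+$.*

*Proof.* Here $\mathsf E=[E_0,E_1]\cup[E_2,\infty)$, so $U$ is a Lamé potential. We use its classical properties [WW, Chs. 22–23]. After a translation,
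$$U=\text{const}-2\varkappa^2\operatorname{dn}^2(\varkappa z).$$
Its periods are $\pi/p_+$ and $2iL$, and its poles are at $iL$ modulo periods. By Section 6, $L>T$.

The nonconstant Fourier coefficients of $U$ are negative. By (5), $r'=\operatorname{Im}U(x-iT)$. Hence
$$r=\sum_j r_je^{2ijp_+x},\qquad r_j=r_{-j}>0\quad(j\ne0).$$

By Hermite's formula, $\psi$ has a simple pole at each pole of $U$, and
$$\psi(z+2iL,P)=e^{-2Lp^\vee(P)}\psi(z,P).$$
Here $p^\vee=k+O(1/k)$ is an abelian integral whose only pole is at $\infty$. This multiplier is unimodular on $\mathbb R\setminus\mathsf E$, where $\psi^*=\psi$. It is real on the bands, where $\psi^*=\psi\circ\sigma$.

So $\operatorname{Re}p^\vee$ vanishes on $\mathbb R\setminus\mathsf E$ and extends from $\mathbb H$ across the bands by even reflection. By the minimum principle, it is positive in the interior of the bands. Also $dp-dp^\vee$ is a constant multiple of $dE/\sqrt\Delta$. So $p-\operatorname{Re}p^\vee$ increases from $0$ to $p_+$ along $[E_0,E_1]$. Therefore
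$$F_1(z+2iL)=e^{-2L\xi}F_1(z)\quad\text{with}\quad0<\xi<m.$$

The function $F_1$ has one simple pole in each period rectangle. Integrating around such a rectangle gives
$$F_1=\text{const}\sum_j\frac{e^{i\xi_jz}}{\sinh L(\xi_j-\xi)},\qquad\xi_j=m+2jp_+.$$
Put $f_j=\cosh(T\xi_j)/\sinh L(\xi_j-\xi)$ and $\Lambda(t)=t\tanh Tt$. The boundary condition for $u_1$ reads
$$\Lambda(\xi_j)f_j=\sum_l r_{j-l}f_l.$$

Suppose $m\le p_+$. For $j\ge0$ put $\xi_j'=-\xi_{-1-j}$ and $g_j=-f_{-1-j}$. Then $\xi'_j\ge\xi_j>\xi>0$. Since $\cosh Tt/\sinh Lt$ decreases for $t>0$, we get $0<g_j<f_j$. With all sums over nonnegative indices,
$$\Lambda(\xi_j)f_j=\sum_l r_{j-l}f_l-\sum_l r_{j+l+1}g_l,\qquad
\Lambda(\xi_j')g_j=\sum_l r_{j-l}g_l-\sum_l r_{j+l+1}f_l .$$
Multiply the first equation by $g_j$ and the second by $f_j$. Subtracting and summing gives
$$\sum_j\big(\Lambda(\xi_j)-\Lambda(\xi_j')\big)f_jg_j=\sum_{j,l}r_{j+l+1}(f_jf_l-g_jg_l).$$
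The left side is nonpositive and the right side is positive, a contradiction. ∎

**Proof of Theorem 2.** An embedded annulus or Möbius band is nonplanar, so Theorem 1 applies. Its central curve $u(x)=(2CF_1(x),0)$, for $0\le x\le\ell$, is a simple closed plane curve. Its velocity is $2C\psi_\tau\psi_{-\tau}$, so by (F3) its total turning is $m\ell$. Hopf's Umlaufsatz gives $m\ell=2\pi$. Hence
$$0<p(-\tau)\ell\le\pi\le p(\tau)\ell.$$

A left gap would give $0<p_-\ell<\pi$, contradicting (3). So $b=0$. A right gap would then give $\pi<p_+\ell<2\pi$ by Lemma 12, again contradicting (3).

So $U$ is constant. Since $0\le n<m$, either $n=0$ or $m=2n$. These are the critical catenoid and the critical Möbius band. ∎

## 8. Continuous families

**Proof of Theorem 3.** For balanced domains with $s>0$, consider
$$\mathcal P(s,a,b)=(m,\,n,\,p_-)/p_+.$$
This map is continuous. At $b=0$ this needs a check. As $b\to0$ the leftmost band shrinks to a point, and the gap condition in (F1) forces $\gamma_1$ to converge to that point. So $p_-\to0$, and $dp$ converges to the one-gap differential.

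We claim that $m/p_+$ is not constant on $\{a=b=0\}$. Let $s\to\pi/2$, so that $s'\to\pi/2$ by Lemma 5. Each circle about $i\pi/2$ with radius in $(\frac\pi2-s,\frac\pi2)$ meets $D$ in three arcs. Their preimages separate, respectively,

- $[E_0,-1]$ from $[0,\infty]$;
- $[1,E_1]$ from $[-\infty,0]$;
- $[E_2,\infty]$ from $[-1,1]$.

The corresponding extremal distances tend to infinity. So $E_0\to-1$, $E_1\to1$ and $E_2\to\infty$.

The point $\gamma_1$ is the mean of $E$ over $[E_1,E_2]$ with respect to $dE/\sqrt{|\Delta|}$, so $\gamma_1\to\infty$. Thus $dp/p_+$ on $[E_0,E_1]$ converges to $dE/(\pi\sqrt{1-E^2})$, and $m/p_+=2p(0)/p_+\to1$. Since $m/p_+>1$ by Lemma 12, the claim follows.

Choose $s_1,s_2>0$ and a rational number $\nu$ strictly between the values of $m/p_+$ at $(s_1,0,0)$ and $(s_2,0,0)$. These strict inequalities persist for $0\le a,b\le\varepsilon$ if $\varepsilon$ is small. The second component of $\mathcal P$ vanishes exactly when $a=0$ and is positive otherwise. The same holds for the third component and $b$.

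By the Poincaré–Miranda theorem, for every large integer $M$, the map $\mathcal P$ takes both values
$$(\nu,\ 0,\ 1/M)\qquad\text{and}\qquad(\nu,\ 1/M,\ 1/M).$$
Take $M$ with $M\nu$ an even integer, and put $\ell=\pi M/p_+$. Then (3) holds. The first value gives annuli in $\mathbb B^3$, and the second gives Möbius bands in $\mathbb B^4$. Since $p_-\ell=\pi$, the least period of $U$ is $\ell$. So these surfaces are neither rotational nor multiply covered.

Both gaps are present, so $\operatorname{Iso}(\mathsf E)$ is a 2-torus, and its translation orbits are circles. By (5), congruent immersions have potentials that differ by $x\mapsto\pm x+x_0$. A suitable short arc transverse to the orbits therefore gives pairwise noncongruent immersions. Different values of $M$ give different families. ∎

## References

[BBEIM] E. Belokolos, A. Bobenko, V. Enol'skii, A. Its, V. Matveev, *Algebro-Geometric Approach to Nonlinear Integrable Equations*, Springer, 1994.

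[CG] O. Chodosh, M. Gianocca, preprint, 2026; see the account in [PZ, §1].

[FHM] I. Fernández, L. Hauswirth, P. Mira, *Free boundary minimal annuli immersed in the unit ball*, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2208.14998.

[FS1] A. Fraser, R. Schoen, *Uniqueness theorems for free boundary minimal disks in space forms*, Int. Math. Res. Not. (2015).

[FS2] A. Fraser, R. Schoen, *Sharp eigenvalue bounds and minimal surfaces in the ball*, Invent. Math. 203 (2016).

[FS3] A. Fraser, R. Schoen, *Some results on higher eigenvalue optimization*, arXiv:1910.03547.

[FSa] A. Fraser, P. Sargent, *Existence and classification of $S^1$-invariant free boundary annuli and Möbius bands in $\mathbb B^n$*, arXiv:1910.03238.

[FTY] X.-Q. Fan, L.-F. Tam, C. Yu, *Extremal problems for Steklov eigenvalues on annuli*, Calc. Var. PDE 54 (2015).

[GH] F. Gesztesy, H. Holden, *Soliton Equations and Their Algebro-Geometric Solutions I*, Cambridge, 2003.

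[Hi] N. Hitchin, *Harmonic maps from a 2-torus to the 3-sphere*, J. Differential Geom. 31 (1990).

[KM] N. Kapouleas, P. McGrath, *Free boundary minimal annuli immersed in the unit 3-ball*, preprint, 2022.

[KS] M. Kilian, G. Smith, *On the elliptic sinh-Gordon equation with Durham boundary conditions*, arXiv:2003.11501.

[MO] V. Marchenko, I. Ostrovskii, *A characterization of the spectrum of Hill's operator*, Mat. Sb. 97 (1975).

[Po] K. Pohlmeyer, *Integrable Hamiltonian systems and interactions through quadratic constraints*, Comm. Math. Phys. 46 (1976).

[Pom] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[PZ] D. Parise, J. J. Zhu, *Uniqueness of free boundary minimal annuli*, arXiv:2609.17512.

[Sk] E. Sklyanin, *Boundary conditions for integrable equations*, Funct. Anal. Appl. 21 (1987).

[So] R. Souam, *Remarks on the critical catenoid and an overdetermined eigenvalue problem in $\mathbb S^2$*, arXiv:2610.06386.

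[To] C. Toro Cardona, *Non-existence of free boundary minimal Möbius bands in the unit three-ball*, arXiv:2404.11101.

[WW] E. Whittaker, G. Watson, *A Course of Modern Analysis*, 4th ed., Cambridge, 1927.
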